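\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[thmintro]{Hypothesis}
\newtheorem{df}[pr]{Definition}
\theoremstyle{remark}
\newtheorem{exintro}[thmintro]{Example}
\newtheorem{rmk}[pr]{Remark}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Wb}{\overline{\mathrm{W}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\qf}[1]{\langle #1\rangle}

\begin{document}
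\title{A quadratically enriched WDVV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a WDVV equation for the quadratically enriched counts of rational curves on del Pezzo surfaces defined by Kass, Levine, Solomon and Wickelgren. The point constraints may have arbitrary residue fields. The rank of the equation is the WDVV equation of Gromov--Witten theory. Its Witt class extends the open WDVV equations for Welschinger invariants from $\R$ to any perfect field of characteristic $\neq 2,3$. Both come from one linear equivalence on the universal curve. The surface may be any rational del Pezzo surface of degree $\geq 2$, and in characteristic zero any $\A^1$-connected one. For blow-ups of the plane we deduce a recursion, involving no division, that computes invariants of arbitrary degree from finitely many initial values. The proof is algebraic and does not use the real case.
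\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The numbers $n_d$ of complex rational plane curves of degree $d$ through $3d-1$ general points satisfy Kontsevich's formula
\begin{equation}\label{eq:Kon}
n_d=\sum_{d_1+d_2=d}d_1d_2\,n_{d_1}n_{d_2}\left(d_1d_2\binom{3d-4}{3d_1-2}-d_1^2\binom{3d-4}{3d_1-1}\right).
\end{equation}
This is an instance of the WDVV equations \cite{KM,RT}. Over $\R$, Welschinger \cite{Wel} obtained invariants by counting real rational curves with signs. Solomon \cite{Sol} discovered that they satisfy a different system, the open WDVV equations. These were proved by topological and analytic methods by Chen \cite{Chen}, and in a general Lagrangian setting by Solomon and Tukachinsky \cite{ST}. They determine the Welschinger invariants of the real blow-ups of the plane \cite{HS,CZ}.

Following Levine \cite{Lev}, Kass, Levine, Solomon and Wickelgren \cite{KLSW} found a common refinement of the two counts. Let $S$ be an $\A^1$-connected del Pezzo surface over a field $k$, let $D\in\Pic(S)$, and let $\sigma$ be an \'etale $k$-algebra of degree $-K_S\cdot D-1$. Their invariant lies in the Grothendieck--Witt ring $\GW(k)$ and is given by
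\begin{equation}\label{eq:count}
N_{S,D,\sigma}=\sum_f\Tr_{k(f)/k}\qf{\mu(f)}.
\end{equation}
The sum runs over the rational curves of class $D$ through a general $\sigma$-valued point of $S$. The mass $\mu(f)$ is the product, over the nodes, of the norm of the discriminant of the pair of branches. The rank of $N_{S,D,\sigma}$ is the Gromov--Witten invariant, and over $\R$ its signature is the Welschinger invariant.

The introduction of \cite{KLSW} poses the problem of unifying the WDVV and open WDVV equations in this setting, over a general field. It points out that the known proofs of the two systems are different. The present paper solves this problem for the surfaces of Hypothesis~\ref{hyp}.

\subsection{Statement of results}

\begin{hyp}\label{hyp}
The field $k$ is perfect of characteristic $\ne2,3$, and $S$ is a del Pezzo surface over $k$ of degree $d_S\geq2$. If $k$ has characteristic zero, $S$ is $\A^1$-connected. Otherwise $S$ is rational over $k$.
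\end{hyp}

Some classes on surfaces of degree $2$ and $3$ are excluded in \cite{KLSW}. They occur in our equations, and we define their invariants in Proposition~\ref{pr:inv} and Section~\ref{sec:charp}.

\subsubsection{Notation}
Let $\sigma$ be an \'etale $k$-algebra, with set of geometric points $I$. The Picard lattice of the blow-up of $S$ at a $\sigma$-valued point is the Galois module
\[
\Lambda_\sigma=\Pic(S_{\bar k})\oplus\bigoplus_{i\in I}\Z e_i .
\]
Write $|\lambda|$ for the anticanonical degree of $\lambda\in\Lambda_\sigma$, so that $|e_i|=1$ and $e_i^2=-1$. Call $\lambda$ \emph{simple}, with \emph{support} $J\subseteq I$, if $|\lambda|\ge1$ and $\lambda=D'-\sum_{i\in J}e_i$ with $D'\in\Pic(S_{\bar k})$. If $\lambda$ is defined over $L$, then $J$ determines a factor $\sigma_J$ of $\sigma\otimes L$, and we put
\[
N(\lambda)=N_{S_L,D',\,\sigma_J\times L^{|\lambda|-1}},\qquad
N^\circ(\lambda)=N_{S_L,D',\,\sigma_J\times L[\sqrt{-1}]}\quad\text{if }|\lambda|=3.
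\]
Here $L[\sqrt{-1}]=L[t]/(t^2+1)$, which need not be a field. Put $N(e_i)=\qf1$, and let $n(\lambda)$ be the rank of $N(\lambda)$.

For a Galois invariant class $\alpha$ we use two index sets. In both, every class is simple or one of the $e_i$, and $L$ denotes the field of definition of the index.
\begin{itemize}
\item $P(\alpha)$ is the set of Galois orbits of pairs $(\gamma,\beta)$ with $\gamma+\beta=\alpha$ and $|\beta|=2$.
\item $Q(\alpha)$ is the set of Galois orbits of data $(\{\gamma,\gamma'\},\beta)$ with $\gamma+\gamma'+\beta=\alpha$ and $|\beta|=1$, such that either $\gamma=\gamma'$, or $\gamma$ and $\gamma'$ are conjugate classes defined over a quadratic extension $L(\sqrt\varepsilon)$.
\end{itemize}

The rank and the Witt class embed $\GW(L)$ in $\Z\times\W(L)$ as a subring of index two, and transfers extend componentwise. In this larger ring put
\[
[m]=(m,\qf1)\quad(m\in\Z),\qquad
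q_{\gamma\gamma'}=\begin{cases}(0,\qf1)&\gamma=\gamma',\\ (0,\qf{2,-2\varepsilon})&\gamma\ne\gamma'.\end{cases}
\]

\subsubsection{The equation}

\begin{thmintro}\label{thm:main}
Assume Hypothesis~\ref{hyp}. Let $D\in\Pic(S)$ have degree $d=-K_S\cdot D\ge4$, with $d\ge5$ if $d_S=2$. Let $\sigma$ be an \'etale algebra of degree $d-3$ and put $\alpha=D-\sum_{i\in I}e_i$. Let $a\in\Pic(S)$, and let $b\in\Lambda_\sigma$ be Galois invariant with $b\cdot\alpha=0$. Then
\begin{multline}\label{eq:main}
(a\cdot b)\,N^\circ(\alpha)
+\sum_{P(\alpha)}(a\cdot\gamma)(b\cdot\gamma)\,[\beta\cdot\gamma]\,\Tr_{L/k}\big(N(\gamma)N(\beta)\big)\\
+\sum_{Q(\alpha)}(-1)^{\gamma\cdot\gamma'}(a\cdot\gamma)(b\cdot\gamma)(\beta\cdot\gamma)\,n(\gamma)\,\Tr_{L/k}\big(q_{\gamma\gamma'}N(\beta)\big)=0 .
\end{multline}
\end{thmintro}

The individual terms lie in $\Z\times\W(k)$, and the equation determines $(a\cdot b)N^\circ(\alpha)$ in $\GW(k)$, including its torsion. If $0\in I$ is a rational point and $H\in\Pic(S)$, one may take $b=H-(H\cdot D)e_0$. The rank of \eqref{eq:main} is then the WDVV recursion of \cite{KM}.

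For $S=\PP^2$ and split $\sigma$, the sum over $Q(\alpha)$ vanishes. Taking $a=H$ to be the class of a line gives the following.

\begin{corintro}\label{cor:P2}
Let $N_d$ and $N_d^\circ$ be the degree $d$ invariants of $\PP^2$ for the algebras $k^{3d-1}$ and $k^{3d-3}\times k[\sqrt{-1}]$. For $d\ge2$,
\[
N^\circ_d=\sum_{d_1+d_2=d}[d_1d_2]\,N_{d_1}N_{d_2}\left(d_1d_2\binom{3d-4}{3d_1-2}-d_1^2\binom{3d-4}{3d_1-1}\right).
\]
\end{corintro}

The rank of this formula is \eqref{eq:Kon}. Its signature is Solomon's formula for one conjugate pair of points.

\subsubsection{Reconstruction}
There is a second equation, in which the divisor $a$ is replaced by a point.

\begin{thmintro}\label{thm:point}
Assume Hypothesis~\ref{hyp}. Let $D\in\Pic(S)$ have degree $d\ge5$, let $\sigma$ have degree $d-5$, and put $\alpha=D-\sum_{i\in I}e_i$. Let $b\in\Lambda_\sigma$ be Galois invariant with $b\cdot\alpha=0$. Then in $\W(k)$,
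\begin{multline}\label{eq:point}
\sum_{P(\alpha)}(b\cdot\gamma)\Tr_{L/k}\big(N^\circ(\gamma)N(\beta)\big)\\
+\sum_{Q(\alpha)}(-1)^{\gamma\cdot\gamma'}(b\cdot\gamma)(\beta\cdot\gamma)\,n(\gamma)\Tr_{L/k}\big(q_{\gamma\gamma'}N(\beta)\big)=0 .
\end{multline}
\end{thmintro}

The Witt ring of a non-real field is a $2$-primary torsion group, so a recursion that divides by integers may lose all information. Ours needs no division.

\begin{thmintro}\label{thm:rec}
Assume Hypothesis~\ref{hyp}, with $S$ a blow-up of $\PP^2_k$ in closed points. Fix an \'etale algebra $\sigma_0$ of degree $n_0$. Consider the invariants
\[
N_{S_L,D,\,\tau\times L^r}\quad\text{and}\quad N_{S_L,D,\,\tau\times L^r\times L[\sqrt{-1}]},
\]
where $L/k$ is finite, $D\in\Pic(S_L)$, $\tau$ is a factor of $\sigma_0\otimes L$, and $r\geq0$. Equations \eqref{eq:main} and \eqref{eq:point} compute all of them, without division, from those with $-K_S\cdot D\le n_0+4$.
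\end{thmintro}

Up to base change, only finitely many of these initial values are nonzero. We make no claim that a single finite set of initial values serves for all $\sigma_0$.

\subsubsection{Examples}

\begin{exintro}
Let $k=\R$, $\sigma=\R^r\times\mathbb C^{l-1}$ and $a=H_1$. Transfers from $\mathbb C$ have signature zero, and $q_{\gamma\gamma'}$ has signature $2$ when $\gamma\ne\gamma'$. For $b=H_2-(H_2\cdot D)e_0$, the signature of \eqref{eq:main} is the relation (SWDVV1) of \cite[Theorem 1]{CZ}. For $b=2H_2-(H_2\cdot D)(e_p+e_{\bar p})$, with $p,\bar p$ a conjugate pair, it is twice (SWDVV2). So we obtain an algebraic proof of these relations for our surfaces.
\end{exintro}

\begin{exintro}
Consider plane cubics with $\sigma=k^2\times k(\sqrt{\varepsilon_1})\times k(\sqrt{\varepsilon_2})$, and put $t_i=\qf{2,2\varepsilon_i}$. Take $a=H$ and $b=H-3e_0$. In $\W(k)$ the sum over $P(\alpha)$ is $2-3t_1-3t_2+t_1t_2$, and the sum over $Q(\alpha)$ is $-(2-t_1)(2-t_2)$. Hence $N^\circ(\alpha)=2+t_1+t_2$, in agreement with \cite[Proposition 8.1]{KLSW}.
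\end{exintro}

\subsubsection{Earlier work}
Quadratically enriched counts have been computed by tropical methods \cite{JMPR} and by an Abramovich--Bertram formula \cite{BW}. Using these, Brugall\'e, Rau and Wickelgren \cite{BRW} express the invariants of rational del Pezzo surfaces of degree $\ge6$ in terms of Welschinger invariants, and conjecture such an expression in lower degree. We use none of these results. Our sums over Galois orbits generalize the binomial and twisted binomial coefficients of \cite{BW}, and the use of Serre's theorem in Section~\ref{sec:witt} follows \cite{BRW}.

The shape of the open equations is due to Solomon \cite{Sol}. So is the idea, used for Theorem~\ref{thm:rec}, of solving for an invariant of one degree from an equation in the next. The boundary terms in Section~\ref{sec:indices} are algebraic counterparts of those in \cite{Chen}. The linear equivalence we start from is a case of the divisor relations of Lee and Pandharipande \cite{LP}.

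\subsection{Outline}
Let $B$ be a divisor of class $b$. Since $b\cdot\alpha=0$, its pullback to a rational curve of class $\alpha$ is the divisor of a function $U$. Intersecting this equivalence with a divisor $A$ of class $a$ gives the closed equation. For the open equation, we mark two conjugate points $z,\bar z$, which map to $A$ and to a conjugate divisor $\bar A$. We then apply the residue theorem for Witt groups on a generic level curve of $U(z)/U(\bar z)$.

Section~\ref{sec:mass} studies the mass in families. Section~\ref{sec:res} gives the form of the residue theorem that we need. Section~\ref{sec:maps} finds the places that can contribute, and Section~\ref{sec:indices} computes their contributions. Section~\ref{sec:proofs} proves the theorems. In Sections~\ref{sec:mass}--\ref{sec:indices}, all fields have characteristic zero.

\section{Masses of rational curves}\label{sec:mass}

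\subsection{Deformations}
Let $X$ be a smooth projective surface. A \emph{rational curve} on $X$ is a map $f\colon C\to X$ from a smooth genus zero curve that is birational onto its image. Degree means anticanonical degree. We use the following standard facts; see \cite[II.1 and II.3]{Kol} and \cite[\S2]{GHS}.

\begin{lm}\label{lm:def}\leavevmode
\begin{enumerate}
\item A general member of a positive-dimensional irreducible family of rational curves is free. For $e\ge1$, the space of rational curves of degree $e$ has pure dimension $e-1$, and it is smooth at free curves.
\item For $e\ge2$, a general rational curve of degree $e$ is an immersion, misses a given finite set, and is transverse to a given reduced curve.
\item Let $f\colon C\to X$ be an unramified map from a nodal genus zero curve whose components have positive degree. Put $N_f=f^*\omega_X^{-1}\otimes\omega_C$. Near $f$, the stack of stable maps is a smooth scheme with tangent space $H^0(N_f)$, and the nodes are smoothed independently. On a component, $N_f$ is the sheaf of normal vector fields with at most simple poles at the nodes, and a pole corresponds to a smoothing. If $P$ is a set of smooth marked points and $N_f(-P)$ is acyclic, then the evaluation map at $P$ is \'etale at $f$.
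\end{enumerate}
\end{lm}

\subsection{The mass in families}
For a rational curve $f$, let $Z_f\subset\operatorname{Sym}^2C$ be the scheme of length two subschemes $\zeta$ on which $f$ is constant. It is finite. Locally it is cut out by the images of two coordinates on $X$ in the line bundle $\mathcal O_\zeta/\mathcal O$. The discriminant $\Delta$ of $\mathcal O_\zeta$ is a section of $(\mathcal O_\zeta/\mathcal O)^{\otimes-2}$. Its zero scheme is the diagonal $C$, on which $\mathcal O_\zeta/\mathcal O=\Omega_C$. Hence
\begin{equation}\label{eq:Zdf}
Z_f\cap\{\Delta=0\}=\{df=0\}\quad\text{as schemes.}
\end{equation}
If $f$ is an immersion, define the square class $\mu(f)$ to be the norm of $\Delta|_{Z_f}$. The length of $Z_f$ is then the arithmetic genus $p_a$ of the image. For a nodal image, $\mu(f)$ is the mass in \eqref{eq:count}.

The next lemma is a version of the orientation theorem of \cite{KLSW2} that needs no classification of singularities.

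\begin{lm}\label{lm:jac}
Let $f$ be a family of rational curves of degree $e$ over a discrete valuation ring with valuation $v$, and let $P$ consist of $e-1$ disjoint sections. Suppose that the generic fiber is an immersion and the special fiber is free. Then $v(\mu)\equiv v(\det d\ev)\pmod2$.
\end{lm}

\begin{proof}
Let $\ell$ be the length of $T=\{df=0\}$ in the total space. The scheme $Z_f$ is a finite relative complete intersection, hence flat. So $v(\mu)\equiv\ell$ by \eqref{eq:Zdf}.

The cokernel of $d\ev$ is $H^1(\mathcal N(-P))$, where $\mathcal N=\operatorname{coker}df$. With $\mathcal M=f^*\omega_X^{-1}\otimes\omega_C$, the Koszul complex of $df$ gives an exact sequence
\[
0\to\mathcal N\to\mathcal M\to\mathcal M|_T\to0 .
\]
The bundle $\mathcal M(-P)$ has degree $-1$, so it is acyclic. Thus $H^1(\mathcal N(-P))$ has length $\ell$.
\end{proof}

\begin{lm}\label{lm:spec}
Consider a family of unramified genus zero stable maps over a discrete valuation ring with residue field $\kappa$, with smooth generic fiber. Then $\mu$ is a unit up to squares. Let $\mu_0$ be its residue.
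\begin{enumerate}
\item If the special fiber has two components $C_1,C_2$, both defined over $\kappa$, then $\mu_0=\mu(C_1)\mu(C_2)$.
\item Suppose that the special fiber is a chain $C\cup C_0\cup C'$ whose ends are conjugate over a field $\kappa(\sqrt\delta)$. Let $\gamma,\gamma'$ be the classes of the ends. Then $\mu_0=(-1)^{\gamma\cdot\gamma'}\mu(C_0)$ modulo norms from $\kappa(\sqrt\delta)$.
\end{enumerate}
\end{lm}

\begin{proof}
On the generic fiber take the scheme of ordered pairs $s\ne t$ with $f(s)=f(t)$. Its closure is finite and flat. It misses the diagonal because $f$ is unramified. So it is an \'etale double cover of its quotient $Z$ by the swap, with a unit discriminant $\Delta$. Thus $\mu$, the norm of $\Delta$, is a unit.

The residue $\mu_0$ is a product over the closed points $\zeta=\{s,t\}$ of $Z$. Each factor is a power of $N_{\kappa(\zeta)/\kappa}\Delta(\zeta)$. Suppose that $s$ and $t$ are smooth points of the fiber lying on one component. Near $(s,t)$ the equation $f(s)=f(t)$ defines a flat complete intersection. So the factor at $\zeta$ is the corresponding factor in the mass of that component.

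In case (1), the two points of any other pair are distinguished by their position, so $\Delta(\zeta)$ is a square. The same holds for the double points of $C_1$ or $C_2$ that involve the node. This proves (1).

In case (2), take the norm of $-\Delta$ instead. Regard the nodes as points of the ends, and consider a pair with at least one point on an end. If it has a point on each end, then $-\Delta(\zeta)=-\delta$ up to squares, which is a norm. Otherwise it singles out one end, so $\sqrt\delta\in\kappa(\zeta)$ and its factor is again a norm. The same applies to the double points of $C_0$ that involve a node. Let $\beta$ be the class of $C_0$ and $\alpha=\gamma+\gamma'+\beta$. We have shown that $(-1)^{p_a(\alpha)}\mu_0=(-1)^{p_a(\beta)}\mu(C_0)$ modulo norms. Finally,
\[
p_a(\alpha)-p_a(\beta)=2p_a(\gamma)+2\beta\cdot\gamma+\gamma\cdot\gamma'-2.\qedhere
\]
\end{proof}

\subsection{Invariance for all classes}
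Let $S$ satisfy Hypothesis~\ref{hyp}. The Weil restriction $T=\Res_{\sigma/k}S$ is $\A^1$-connected and has a rational point. So every class in $\GW(k(T))$ that is unramified in codimension one comes from a unique element of $\GW(k)$; see \cite[\S\S2.3, 2.5, 2.6]{KLSW}.

\begin{pr}\label{pr:inv}
For every $D\in\Pic(S)$ of degree $d\geq1$ and every $\sigma$ of degree $d-1$, the count \eqref{eq:count} at the generic point of $T$ comes from a unique $N_{S,D,\sigma}\in\GW(k)$. This element is compatible with extension of $k$.
\end{pr}

It is the invariant of \cite{KLSW} whenever the latter is defined, by \cite[\S7]{KLSW}.

\begin{proof}
For $d\le2$, the classes that contain rational curves are lines, conics, and $-K_S$ when $d_S=2$. Lines and conics have count $\qf1$. In the last case the curves are the singular fibers of a Lefschetz pencil with two rational base points. The Euler characteristic computation of \cite[\S8.1]{KLSW} applies to this pencil and gives the constant $\qf{-1}\chi^{\A^1}(S)+2\qf1$.

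Let $d\ge3$, and consider a stable map over a point of $T$ of codimension one. Its marked points have distinct images. The reduced image curve moves in a family of dimension at least $d-2$. By Lemma~\ref{lm:def}(1), only two cases are possible.

In the first case the map is a free rational curve, and Lemma~\ref{lm:jac} applies. In the second it is a union of two independent generic rational curves, of degrees $d_1$ and $d_2$, carrying $d_1$ and $d_2-1$ generic marked points. It is then unramified by Lemma~\ref{lm:def}(2). The bundle $N_f(-P)$ has degrees $(-1,0)$, so $\ev$ is \'etale. The mass is a unit by Lemma~\ref{lm:spec}.

In both cases the moduli space is a smooth scheme, and $\ev$ is generically \'etale on the component through the map. So over the local ring of $T$, the moduli space is a finite regular cover whose different $\mathfrak D$ agrees with $(\mu)$ up to a square. A fractional ideal $\mathfrak a$ with $\mu\mathfrak a^2=\mathfrak D^{-1}$ is a unimodular lattice for $\Tr\qf\mu$. Hence the count is unramified. Generic counts commute with base change, which gives the last assertion.
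\end{proof}

\begin{rmk}\label{rmk:fiber}
Suppose that an evaluation map has constant generic count and is \'etale over a point whose fiber consists of unramified maps. By Lemma~\ref{lm:spec}, the mass is a unit up to squares near this fiber. By specialization, the count over this point is the same constant.
\end{rmk}

\section{Residues modulo norms}\label{sec:res}

Let $E=k(j)$, with $j^2=\delta$, be a quadratic field extension. For a field $F\supseteq k$, write $x\in F\otimes_kE$ as $\re x+j\im x$, and let $\bar x$ be its conjugate. A \emph{norm} is a unit of the form $x\bar x$. Put
\[
\Wb(F)=\W(F)/\operatorname{Ann}\qf{1,-\delta}.
\]
This ring is zero if $\delta$ is a square in $F$, which we express by writing $j\in F$. In $\Wb(F)$ we have $\qf{x\bar x}=1$ and $\qf\delta=-1$. Transfers descend to $\Wb$ by the projection formula.

\begin{lm}\label{lm:trace}
The following hold in $\Wb(F)$.
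\begin{enumerate}
\item Let $Z$ be finite \'etale of degree $m$ over $F\otimes E$, and let $R$ be the algebra of its Weil restriction to $F$. Then $\Tr_{R/F}\qf1=m$.
\item Let $m\neq0$, and let $R$ be an $F$-algebra with $R\otimes E=(F\otimes E)[\psi^{\pm1}]/(\psi^m-c)$ and $\bar\psi=\psi^{-1}$. Then $\Tr_{R/F}\qf m=m$.
\end{enumerate}
\end{lm}

\begin{proof}
We may assume $j\notin F$. The form $\qf{1,-\delta}\Tr_{R/F}\qf1$ underlies the Hermitian form $\Tr(x\bar y)$ on $R\otimes E$.

In (1), $R\otimes E=\mathcal O_Z\otimes\overline{\mathcal O_Z}$. Choose a basis $u_i$ of $\mathcal O_Z$ that is orthogonal for the trace form. The $m$ vectors $u_i\otimes\bar u_i$ are orthogonal and their lengths are norms. The other vectors $u_i\otimes\bar u_l$ form hyperbolic pairs.

In (2), the vectors $1,\psi,\dots,\psi^{|m|-1}$ are orthogonal, each of length $|m|$. So $\Tr_{R/F}\qf1=|m|\qf{|m|}$.
\end{proof}

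Let $F$ be a function field in one variable over a field $F_0$, and let $\xi\ne0$ be a differential. At a place $v$ with uniformizer $r$, write $\xi=c\,r^i\,dr$ with $c$ a unit. Put $\partial_v\xi=\qf{c(v)}$ if $i$ is odd, and $\partial_v\xi=0$ if $i$ is even. The residue theorem of Geyer, Harder, Knebusch and Scharlau \cite{GHKS} states that
\begin{equation}\label{eq:recip}
\sum_v\Tr_{\kappa(v)/F_0}\partial_v\xi=0\quad\text{in }\W(F_0).
\end{equation}
If $j\notin\kappa(v)$, a norm has even valuation and its leading coefficient is a norm. So the class of $\partial_v\xi$ in $\Wb(\kappa(v))$ depends only on $\xi$ modulo norms.

Now let $F$ be a function field in two variables over a field $K\supseteq k$. Let $\omega\neq0$ be a $2$-form, and let $\varphi\in F\otimes E$ satisfy $\varphi\bar\varphi=1$.

\begin{df}
A divisorial valuation $v$ of $F/K$ is \emph{active} if $j\notin\kappa(v)$ and the residue of $\varphi$ is transcendental over $K$.
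\end{df}

Suppose that $\varphi$ is transcendental, since otherwise nothing is active. Write $\varphi=(1+j\theta)/(1-j\theta)$ with $\theta\in F$, and put
\[
\eta(\varphi)=\frac{d\varphi}{2j\varphi}=\frac{d\theta}{1-\delta\theta^2}.
\]
The active valuations are the places of $F/K(\theta)$ with $j\notin\kappa(v)$. Write $\omega=\xi\wedge\eta(\varphi)$ and define
\[
\ind(v)=\Tr_{\kappa(v)/K(\theta)}\partial_v\xi\in\Wb(K(\theta)).
\]
These definitions extend to finite products of function fields.

\begin{pr}\label{pr:res}\leavevmode
\begin{enumerate}
\item The sum of $\ind(v)$ over all active valuations is zero.
\item If $\omega$ has even order along $v$, then $\ind(v)=0$.
\item Let $\omega=\mu\,d\re x\wedge d\im x$. Let $L/K$ be finite with $j\notin L$, and let $V$ be a finite set of divisorial valuations whose residue fields are finite extensions of one rational function field $L(\vartheta)$. Put $\psi=(1+j\vartheta)/(1-j\vartheta)$, and fix $c\in L\otimes E$ and $m\in\Z$. Suppose that at each $v\in V$, $\mu$ is a unit, $x$ has valuation one, $x/\bar x$ has residue $\psi$, and $\varphi$ has residue $c\psi^m$. If
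\[
\sum_{v\in V}\Tr_{\kappa(v)/L(\vartheta)}\qf\mu=w\quad\text{with }w\in\Wb(L),
\]
then the active members of $V$ have total index $m\Tr_{L/K}w$.
\end{enumerate}
\end{pr}

\begin{proof}
Part (1) is \eqref{eq:recip}. At an active $v$ with uniformizer $r$, the form $dr\wedge\eta(\varphi)$ has order zero. This gives (2).

In (3), no member of $V$ is active if $m=0$, so let $m\neq0$. Write $x=ru$ with $u$ a unit. To leading order in $r$,
\[
d\re x\wedge d\im x=u\bar u\;r\,dr\wedge\im(du/u)=u\bar u\;r\,dr\wedge\eta(\psi).
\]
On the divisor, $\eta(\varphi)=m\,\eta(\psi)$. Hence $\partial_v\xi=\qf{m\mu}$ in $\Wb(\kappa(v))$. Take the trace to $L(\vartheta)$ and sum over $V$. Then apply Lemma~\ref{lm:trace}(2) to $L(\vartheta)/L(\theta)$.
\end{proof}

\section{Stable maps with a conjugate pair of marked points}\label{sec:maps}

\subsection{The equation modulo norms}
Keep $E=k(j)$. Let $S,D,\sigma,\alpha,b$ be as in Theorem~\ref{thm:main}. We treat two kinds of class $a$ together.
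\begin{itemize}
\item[(A)] $a\in\Pic(S)$.
\item[(B)] $a=e_p$, where $p,\bar p\in I$ are the points of a factor $E$ of $\sigma$, and $b\cdot e_p=0$.
\end{itemize}
Consider ordered triples $(\gamma,\gamma',\beta)$ of degree one classes with sum $\alpha$, each simple or one of the $e_i$. Twist the Galois action so that the elements sending $j$ to $-j$ also swap the first two entries. Let $Q_E(\alpha)$ be the set of orbits. In the next statement, indices whose field of definition $L$ contains $j$ are omitted.

\begin{pr}\label{pr:E}
In $\Wb(k)$,
\begin{multline*}
(a\cdot b)N_{S,D,\sigma\times E}+\sum_{P(\alpha)}(a\cdot\gamma)(b\cdot\gamma)\Tr_{L/k}\big(N(\gamma)N(\beta)\big)\\
+\sum_{Q_E(\alpha)}(-1)^{\gamma\cdot\gamma'}(a\cdot\gamma)(b\cdot\gamma)(\beta\cdot\gamma)\,n(\gamma)\Tr_{L/k}N(\beta)=0 .
\end{multline*}
\end{pr}

The proof occupies this section and the next.

\subsection{The generic blow-up}
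Let $K_0$ be the function field of $\Res_{\sigma/k}S$. Let $X$ be the blow-up of $S_{K_0}$ at the generic $\sigma$-valued point $(p_i)_{i\in I}$. The word \emph{exceptional} refers only to the resulting curves $E_i$.

\begin{lm}\label{lm:pos}
Every rational curve on $X$, over any extension of $K_0$, has positive degree.
\end{lm}

\begin{proof}
This is a classical specialization. Move the $p_i$ to very general points of a smooth anticanonical curve $Y$ of $S$. A rational curve specializes to a sum of rational curves, none of which is the proper transform of $Y$. So its degree is nonnegative. If the degree is zero, its class $D'-\sum m_ie_i$ is trivial on $Y$. This forces all $m_i=0$, and contradicts the ampleness of $-K_S$.
\end{proof}

So the image cycle of a stable map of class $\alpha$ has at most three terms, counted with multiplicity. Only finitely many degree one curves occur in such cycles, and they are defined over $\bar K_0$.

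A degree one curve with simple class and empty support is a $(-1)$-curve of $S$. If its support $J$ is nonempty, its image in $S$ has degree $|J|+1$ and passes through $|J|$ generic points. It is therefore a generic member of its family over the field generated by the remaining $p_i$. In either case it is immersed. For a simple class $\lambda$, the generic count on $X$ through $|\lambda|-1$ points is $N(\lambda)$, by Proposition~\ref{pr:inv}.

\begin{lm}\label{lm:gp}
Let $C,C',C_0$ be rational curves of degree one, with classes $\gamma,\gamma',\beta$ of sum $\alpha$. Suppose that $C$ is not exceptional, and that some Galois element, possibly the identity, exchanges $\gamma$ and $\gamma'$. Then $\gamma$ and $\gamma'$ are simple, and $\beta$ is simple or exceptional. The curves $C$ and $C'$ are transverse to $C_0$. If $C=C'$, it is a $(-1)$-curve. Otherwise the three curves have no common point.
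\end{lm}

\begin{proof}
Recall that $I\neq\emptyset$ and $\alpha\cdot e_i=1$ for all $i$. Suppose first that $C_0$ is not exceptional. Then the three classes are simple, and their supports partition $I$. If $\gamma$ has nonempty support, so does $\gamma'$, and we apply Lemma~\ref{lm:def}(2) to $C$ and $C'$. Otherwise $C$ and $C'$ are $(-1)$-curves, and we apply it to $C_0$.

Suppose that $C_0=E_i$. By symmetry $\gamma\cdot e_i=\gamma'\cdot e_i=1$, which gives transversality. The classes $\gamma,\gamma'$ are simple and their supports meet only in $i$. If the support of $\gamma$ is larger than $\{i\}$, apply Lemma~\ref{lm:def}(2) on the blow-up of $S$ at $p_i$. It shows that $C$ misses $C'\cap E_i$. Otherwise $d=4$, so $d_S\ge3$, and $C,C'$ come from conics through the generic point $p_i$. They are $(-1)$-curves. If they are distinct, the conics belong to different pencils and are transverse at $p_i$.
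\end{proof}

\subsection{The surface $\Sigma$}
In case (A), the equation is linear in $a$. So we may take $a$ very ample on $S$ and of positive genus. Let $A$ be the pullback to $X$ of the member of $|a|$ given by the generic point of $\Res_{E/k}|a|$. Geometrically, $A$ and its conjugate $\bar A$ are independent generic members. In case (B), put $A=E_p$ and $\bar A=E_{\bar p}$.

Represent $b$ by $B=B^+-B^-+\sum c_iE_i$, where $B^\pm$ are pulled back from generic very ample curves of positive genus on $S$. Let $K$ be the purely transcendental extension of $K_0$ generated by the parameters of $A$ and $B^\pm$. Write $\Res$ for Weil restriction from $K\otimes E$ to $K$.

Let $M$ be the surface parametrizing rational curves $f\colon C\to X$ of class $\alpha$. Let $\Sigma$ parametrize triples $(f,z,\bar z)$ with $z,\bar z\in C$, $f(z)\in A$ and $f(\bar z)\in\bar A$. We give it the $K$-structure in which $z$ and $\bar z$ are conjugate. It has pure dimension two and is finite over $M$. By Lemma~\ref{lm:def}, the evaluation map $\Sigma\to\Res A$ is generically \'etale.

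On the generic curve, $f^*B$ is the divisor of a function $U$. Choose a nonconstant function $x$ on $A$, and write $x$ also for its value at $f(z)$. We apply Section~\ref{sec:res} to the function fields of the components of $\Sigma$, with
\[
\varphi=U(z)/U(\bar z),\qquad\omega=\mu(f)\,d\re x\wedge d\im x .
\]
Changing $x$ multiplies $\omega$ by a norm. So at each valuation we may take $x$ to be a local coordinate on $A$ at the points concerned.

After a finite extension, a valuation $v$ determines a stable limit $f_0\colon C\to X$ of the unmarked map, together with limit points $z,\bar z\in C$. If $j\notin\kappa(v)$, some element of the decomposition group sends $j$ to $-j$. It induces a semilinear automorphism of $f_0$ exchanging $z$ and $\bar z$, which we call the \emph{symmetry}.

\begin{lm}\label{lm:phi}
Suppose that $z,\bar z$ are smooth points of $C$, lie on one component $C_1$, and have images outside the support of $B$. For each node $y\in C_1$, let $C_y$ be the subcurve attached at $y$. Then the residue of $\varphi$ is $u(z)/u(\bar z)$, where $u$ is a function on $C_1$ with divisor
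\[
f_0^*B|_{C_1}+\sum_y(b\cdot f_{0*}C_y)\,y .
\]
In particular, $v$ is not active if $f_0|_{C_1}$ and the points $y,z,\bar z$ are defined over $\bar K$.
\end{lm}

\begin{proof}
Take a regular semistable model, and scale $U$ to be a unit along $C_1$. Then $\operatorname{div}U=f^*B+V$, with $V$ vertical and not containing $C_1$. Let $V_y$ be the part of $V$ on the subcurve attached at $y$. Intersecting $\operatorname{div}U$ with that subcurve gives $V_y\cdot C_1=b\cdot f_{0*}C_y$. Take $u=U|_{C_1}$.
\end{proof}

The next lemma rules out double covers of $(-1)$-curves. It is a special case of the balancing condition for relative stable maps; compare \cite{Gat}.

\begin{lm}\label{lm:double}
Suppose that a non-exceptional curve $G$ occurs more than once in the image cycle of $f_0$. Then $C$ is a chain of three components whose ends map isomorphically to $G$.
\end{lm}

\begin{proof}
Since $\alpha\cdot e_i=1$, the cycle is $2G+C_0$ with $C_0\ne G$. By Lemma~\ref{lm:gp}, $G$ is a $(-1)$-curve transverse to $C_0$. On a regular semistable model, let $F_y$ be a subcurve attached to $C_0$ at a point $y$. By stability it maps onto $G$, with some degree $m\ge1$.

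Write $f^*G=H+V$, with $H$ horizontal and $V$ vertical, and let $V_y$ be the part of $V$ on $F_y$. Transversality gives $V_y\cdot C_0\le1$. Therefore
\[
-m=f^*G\cdot F_y=H\cdot F_y-V_y\cdot C_0\ge-1 .
\]
So $m=1$, there are two such subcurves, and in the stable model each is irreducible.
\end{proof}

\subsection{Classification of active valuations}

\begin{pr}\label{pr:class}
Let $v$ be active. Then either $\omega$ has even order along $v$, or the limit has one of the following types.
\begin{itemize}
\item[I.] The point $(f_0(z),f_0(\bar z))$ lies in $\Res(A\cap B^+)$ or $\Res(A\cap B^-)$.
\item[II.] The curve is $G\cup C_2$. Here $G$ has simple class of degree one and carries $z,\bar z$, and $C_2$ is a generic rational curve of degree two.
\item[III.] The curve is a chain $G\cup C_0\cup G'$ of curves as in Lemma~\ref{lm:gp}, with $z\in G$ and $\bar z\in G'$.
\end{itemize}
\end{pr}

\begin{proof}
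The curve $A$ misses every $E_i$ with $c_i\ne0$. So if $f_0(z)$ or $f_0(\bar z)$ lies on the support of $B$, the symmetry shows that we are in type I. Assume from now on that neither does. If $z$ and $\bar z$ are the same smooth point, then $\varphi$ has residue $1$ and $v$ is not active. We distinguish cases by the number of terms in the image cycle.

\emph{One term.} By Lemma~\ref{lm:phi}, $f_0$ is transcendental over $K$, so $v$ is centered on a curve in $\Sigma$. If $f_0$ is an immersion, then $N_f(-z-\bar z)$ has degree $-1$. So $\Sigma\to\Res A$ is \'etale, the mass is a unit, and $\omega$ has even order.

Otherwise $f_0$ is a generic point of a curve in $M$ defined over $\bar K_0$, and it is free. It is transverse to $A$ and $\bar A$, by Bertini's theorem in case (A) and because $\alpha\cdot e_p=1$ in case (B). So $\Sigma$ is smooth there, and it is the transverse preimage of $\Res A$ under the two-point evaluation map. The Jacobian of $\Sigma\to\Res A$ is therefore the restriction of $\det d\ev$. By Lemma~\ref{lm:jac}, $\omega$ has even order.

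\emph{Two terms.} The curve is $G\cup C_2$, with degrees one and two, and the symmetry preserves each component. If $z$ were the node, so would be $\bar z$. This is impossible because $G$ misses $A\cap\bar A$. So $z$ and $\bar z$ are smooth points of one component. By Lemma~\ref{lm:phi}, $C_2$ is transcendental over $K$, hence generic in its family.

Since $C_2\cdot e_i\ge0$, the class of $G$ is simple or exceptional. So $f_0$ is unramified by Lemma~\ref{lm:def}(2). If $z,\bar z\in C_2$, then $N_f(-z-\bar z)$ has degrees $(0,-1)$. So $\Sigma\to\Res A$ is \'etale, the mass is a unit, and $\omega$ has even order. If $z,\bar z\in G$, then $G$ meets both $A$ and $\bar A$. So it is not exceptional, and we are in type II.

\emph{Three terms.} Suppose first that we are in case (B) and that $E_p$ is a term. By symmetry the curve is a chain $E_p\cup C_0\cup E_{\bar p}$. The class $b$ has degree zero on each component, so $U$ specializes to a function on $C$. This function is constant on the two ends. Hence the residue of $\varphi$ is algebraic over $K$, and $v$ is not active.

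In all other cases, $f_0(z)$ and $f_0(\bar z)$ are smooth points of the reduced image, lying on non-exceptional curves. By Lemma~\ref{lm:double}, every component over a non-exceptional curve is birational onto it, and its nodes lie over singular points of the reduced image. So Lemma~\ref{lm:phi} shows that $z$ and $\bar z$ lie on different components $G$ and $G'$. These are exchanged by the symmetry.

If $G$ and $G'$ have the same image, Lemma~\ref{lm:double} gives type III. Otherwise, by Lemma~\ref{lm:gp}, the three image curves have no common point, so no component is contracted. Then $C$ is a chain, and by symmetry its ends are $G$ and $G'$.
\end{proof}

\section{Local indices}\label{sec:indices}

We sum the indices of each type by Proposition~\ref{pr:res}(3). Choose $x$ with a simple zero at each point where $A$ meets $B^\pm$ or one of the non-exceptional degree one curves under consideration. In the charts below the general map is an immersion of a smooth curve, so the charts are birational to unions of components of $\Sigma$.

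\subsection{Type I}
A point of $\Res(A\cap B^\pm)$ is a generic point of $\Res X$ over $K_0$, because $A$ and $B^\pm$ are generic and very ample on $S$. So $\Sigma\to\Res A$ is \'etale over it, and the count of the fiber is $N_{S,D,\sigma\times E}$.

At a point of this fiber, $\re x$ and $\im x$ are local parameters, and $\varphi$ is a unit times $(x/\bar x)^{\pm1}$. After blowing up the point, $\varphi$ becomes a morphism to $\PP^1$. So the exceptional divisor is the only valuation with this center that can be active. Apply Proposition~\ref{pr:res}(3) with $m=\pm1$, and then Lemma~\ref{lm:trace}(1) to $A\cap B^\pm$. The total index of type I is
\begin{equation}\label{eq:I}
(a\cdot b)\,N_{S,D,\sigma\times E}.
\end{equation}
In case (B) there are no such points, and $a\cdot b=0$.

\subsection{Type II}
Fix $G$, of class $\gamma$, and a pair $(z,\bar z)\in\Res(G\cap A)$. Let $L$ be their field of definition, assume $j\notin L$, and put $\beta=\alpha-\gamma$. Since $G$ has odd degree, its normalization is $\PP^1_L$. Choose an affine coordinate $t$ on it, and let $y\in G$ be the node of $G\cup C_2$.

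By Lemma~\ref{lm:def}(3), the space of stable maps is smooth at $G\cup C_2$. The smoothing parameter $r$ of the node is an equation for the boundary divisor. As $A$ is transverse to $G$, marking $z$ and $\bar z$ gives an \'etale cover. So the valuations of type II are the boundary divisors of this cover. By Lemma~\ref{lm:phi}, they can be active only if $y$ is generic on $G$, and then $\varphi$ has residue
\[
c_1\left(\frac{t(\bar z)-t(y)}{t(z)-t(y)}\right)^{b\cdot\gamma},\qquad c_1\in L\otimes E.
\]

The normal bundle of $G$ is $\mathcal O(-1)$. Let $\nu$ be a rational section of it with divisor $-\infty$. The vector $\partial/\partial r$ restricts on $G$ to a normal field with a simple pole at $y$ and no other pole. Such a field is a nonzero multiple of $\nu/(t-t(y))$. The point $f(z)$ moves along $A$, which is transverse to $G$. Hence $x$ has valuation one, and $x/\bar x$ has residue
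\[
\psi=c_2\,\frac{t(\bar z)-t(y)}{t(z)-t(y)},\qquad c_2\in L\otimes E .
\]
So Proposition~\ref{pr:res}(3) applies, with $L(\vartheta)=L(t(y))$ and $m=b\cdot\gamma$. The set $V$ consists of the irreducible curves $C_2$ of class $\beta$ through the generic point $y$ of $G$. By Lemma~\ref{lm:spec}(1), the mass has residue $\mu(G)\mu(C_2)$.

It remains to count these curves. The other stable maps of class $\beta$ through $y$ have the form $G\cup C_0$, with $\alpha=2\gamma+[C_0]$, joined at a point $y_0$. By Lemma~\ref{lm:gp} they are unramified. The bundle $N_f(-y)$ has degrees $(-1,0)$, so the evaluation map is \'etale at them, as it is at each $C_2$. Remark~\ref{rmk:fiber} gives
\[
\sum_{C_2}\Tr\qf{\mu(G)\mu(C_2)}=\qf{\mu(G)}N(\beta)-\sum_{(C_0,y_0)}\Tr\qf{\mu(C_0)}.
\]
The right side comes from the field of definition of $G$. By Lemma~\ref{lm:trace}(1), summing over $(z,\bar z)$ multiplies it by $a\cdot\gamma$. Summing also over $G$, we find that the total index of type II is
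\begin{equation}\label{eq:II}
\sum_{P(\alpha)}(a\cdot\gamma)(b\cdot\gamma)\Tr\big(N(\gamma)N(\beta)\big)-\Xi,
\end{equation}
where
\[
\Xi=\sum_{(G,C_0,y_0)}(a\cdot\gamma)(b\cdot\gamma)\Tr\qf{\mu(C_0)}.
\]
The term $\Xi$ will cancel against type III.

\subsection{Type III}
A chain $G\cup C_0\cup G'$ of type III is unramified, by Lemma~\ref{lm:gp}. The bundle $N_f(-z-\bar z)$ has degrees $(-1,1,-1)$ and is acyclic. So the two-point evaluation map is \'etale there. The preimage of $\Res A$ is a smooth surface, with local parameters $\re x$ and $\im x$.

Since $G$ is rigid, the smooth divisor along which the node on $G$ persists lies in the smooth divisor $\{f(z)\in G\}$. So the two coincide near the chain. Hence $x$ and $\bar x$ are smoothing parameters for the two nodes.

Let $\mathcal G$ and $\mathcal G'$ be the divisors of the universal curve swept out by the two ends. Put $m=b\cdot\gamma=b\cdot\gamma'$. The divisor $f^*B+m(\mathcal G+\mathcal G')$ has degree zero on all three components. So we may take it to be the divisor of $U$, and $\varphi$ is a unit times $(x/\bar x)^m$. As in type I, only the exceptional divisor of the blow-up can be active. By Proposition~\ref{pr:res}(3) and Lemma~\ref{lm:spec}(2), the chain contributes
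\begin{equation}\label{eq:chain}
(-1)^{\gamma\cdot\gamma'}(b\cdot\gamma)\Tr\qf{\mu(C_0)}.
\end{equation}

Fix an index in $Q_E(\alpha)$ and a curve $C_0$ of class $\beta$, with common field of definition $L'$ over $K$. Consider triples $(G,z,y)$, where $G$ is a curve of class $\gamma$, $z\in G\cap A$, and $y$ is an intersection of a branch of $G$ with a branch of $C_0$. By Lemma~\ref{lm:gp}, they form an \'etale scheme $Z$ over $L'\otimes E$ of degree
\[
n(\gamma)(a\cdot\gamma)(\beta\cdot\gamma).
\]
A geometric point of the Weil restriction of $Z$ is a pair of triples $(G,z,y)$ and $(G',\bar z,y')$. It defines a chain unless the two attaching points on $C_0$ coincide. By Lemma~\ref{lm:gp}, this happens exactly when $(G,y)=(G',y')$, and then $\gamma\cdot\gamma'=-1$.

We first sum \eqref{eq:chain} over the whole Weil restriction of $Z$, using Lemma~\ref{lm:trace}(1). We then subtract the excluded points. These are given by a triple $(G,C_0,y_0)$ as in $\Xi$ and a point of the Weil restriction of $G\cap A$. By Lemma~\ref{lm:trace}(1) again, the expression \eqref{eq:chain} sums over them to $-\Xi$. The total index of type III is therefore
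\begin{equation}\label{eq:III}
\sum_{Q_E(\alpha)}(-1)^{\gamma\cdot\gamma'}(a\cdot\gamma)(b\cdot\gamma)(\beta\cdot\gamma)\,n(\gamma)\Tr N(\beta)+\Xi .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pr:E}]
By Propositions~\ref{pr:res} and~\ref{pr:class}, the sum of \eqref{eq:I}, \eqref{eq:II} and \eqref{eq:III} vanishes in $\Wb(K(\theta))$. The term $\Xi$ cancels, and the other terms come from $k$. The field $K(\theta)$ is the function field of a smooth $k$-variety with a rational point. So $\W(k)\to\W(K(\theta))$ is injective, and hence so is $\Wb(k)\to\Wb(K(\theta))$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

In Sections~\ref{sec:witt} and~\ref{sec:rank}, the field $k$ has characteristic zero.

\subsection{The Witt classes}\label{sec:witt}
Passing to $\Wb$ loses information. We recover it by taking $E$ generic. Apply Proposition~\ref{pr:E} over the field $k(\delta)$, with $\delta$ an indeterminate and $E=k(\sqrt\delta)$. The map $\W(k)\to\Wb(k(\delta))$ is injective, because the first residue of $\qf{1,-\delta}w$ at $\delta=0$ is $w$.

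For fixed $D'$ and $\tau$, the assignment $E'\mapsto N_{S,D',\tau\times E'}$ is a Witt invariant of quadratic \'etale algebras, by Proposition~\ref{pr:inv}. By Serre's theorem \cite[Theorem 29.2]{GMS}, every such invariant has the form $w_0+w_1\Tr_{E'}\qf1$ with $w_0,w_1\in\W(k)$. The trace form $\qf{2,2\delta}$ of $E$ vanishes in $\Wb(k(\delta))$. The trace form of $k[\sqrt{-1}]$ vanishes in $\W(k)$. Hence
\begin{equation}\label{eq:Ei}
N_{S,D',\tau\times E}=N_{S,D',\tau\times k[\sqrt{-1}]}\quad\text{in }\Wb(k(\delta)).
\end{equation}
The same holds over finite extensions of $k$.

Next consider an unordered datum $(\{\gamma,\gamma'\},\beta)$ with field of definition $L$ over $k$. If $\gamma=\gamma'$, it gives one index in $Q_E(\alpha)$, defined over $L(\delta)$. If $\gamma\ne\gamma'$ are both defined over $L$, it gives an index whose field contains $j$, and this is omitted. If they are conjugate over $L(\sqrt\varepsilon)$, it gives one index, defined over $L(\sqrt{\varepsilon\delta})$. The trace form of this field over $L(\delta)$ is
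\[
\qf{2,2\varepsilon\delta}=\qf{2,-2\varepsilon}\quad\text{in }\Wb(L(\delta)).
\]
So the sum over $Q_E(\alpha)$ becomes the sum over $Q(\alpha)$ with weights $q_{\gamma\gamma'}$. Together with \eqref{eq:Ei}, case (A) gives the Witt component of \eqref{eq:main}.

For Theorem~\ref{thm:point}, use case (B) with the algebra $\sigma\times E$ and the class $\alpha-e_p-e_{\bar p}$. The first term vanishes. In the first sum, a nonzero term has first class $\gamma-e_p-e_{\bar p}$ with $(\gamma,\beta)\in P(\alpha)$. By \eqref{eq:Ei}, the invariant of this class becomes $N^\circ(\gamma)$. In the second sum, a nonzero term has index $(\gamma-e_p,\gamma'-e_{\bar p},\beta)$ with $\gamma,\gamma',\beta\in\Lambda_\sigma$. The twisted action on such indices is the twisted action on $(\gamma,\gamma',\beta)$, and the intersection numbers that occur are unchanged. The preceding paragraph now gives \eqref{eq:point}.

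\subsection{The rank}\label{sec:rank}
The rank of \eqref{eq:main} is classical. We derive it from the same linear equivalence. Work over an algebraically closed field, and consider the curve of stable maps of class $\alpha$ through a generic point of $X$.

Each member is a free rational curve or has the form $G\cup C_2$, where $G$ has degree one and the generic curve $C_2$ carries the point. By Lemma~\ref{lm:def}, the universal curve $Y$ is a smooth surface. The map $f\colon Y\to X$ has degree $n(\alpha)$.

The divisor $f^*B+\sum(b\cdot G)\,G$, summed over the reducible fibers, has degree zero on every component of every fiber and on the marked section. So it is numerically trivial. There are $(\beta\cdot\gamma)n(\gamma)n(\beta)$ reducible fibers of type $(\gamma,\beta)$. Fibers with $G$ exceptional have $a\cdot G=0$. Intersecting with $f^*a$ gives
\[
(a\cdot b)\,n(\alpha)+\sum_{(\gamma,\beta)}(a\cdot\gamma)(b\cdot\gamma)(\beta\cdot\gamma)\,n(\gamma)n(\beta)=0 .
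\]
This is the rank of \eqref{eq:main}. Theorems~\ref{thm:main} and~\ref{thm:point} are now proved in characteristic zero.

\subsection{Positive characteristic}\label{sec:charp}
Let $R$ be a complete discrete valuation ring with residue field $k$, uniformizer $\pi$, and fraction field $F$ of characteristic zero. The surface $S$ lifts to a del Pezzo surface $\widetilde S$ over $R$ with the same Picard lattice and Galois action; see \cite[\S4.2]{KLSW}. Fix such a lift. \'Etale algebras over $k$ lift uniquely to $R$.

Since $S$ is rational, it has a rational point and contracts to a del Pezzo surface of degree at least $5$ \cite{Isk}. The point and the contracted classes lift. So $\widetilde S_F$ has the same two properties, and it is rational \cite{Isk}. Hence it is $\A^1$-connected \cite[Corollary 2.3.7]{AM}.

Let $s\colon\GW(F)\to\GW(k)$ be the ring homomorphism sending $\qf{u\pi^i}$ to $\qf{u\bmod\pi}$ for each unit $u$. It preserves ranks, descends to Witt rings, and commutes with transfers along unramified extensions.

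When the invariant $N_{S,D,\sigma}$ of \cite{KLSW} is defined, its generic value is, by construction, the reduction of a nondegenerate form on an open subset of $\Res_{\sigma/R}\widetilde S$. The generic fiber of this form is the count for $\widetilde S_F$; see \cite[\S\S2.4, 4.2]{KLSW}. Therefore
\[
N_{S,D,\sigma}=s(N_{\widetilde S_F,D,\sigma}).
\]
For the remaining classes we take this as the definition, and likewise over finite extensions of $k$. Applying $s$ to the equations for $\widetilde S_F$ completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:point}.\qed

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Let $H$ be the pullback of the class of a line. We induct on $h=D\cdot H$, for all $L$ and $\tau$ at once. A class with $h\le0$ contains a rational curve only if it is a curve contracted by $S\to\PP^2$, which has degree one. In particular, every nonzero term of a sum over $P(\alpha)$ has $\beta\cdot H\ge1$. So let $h\ge1$ and $-K_S\cdot D\ge n_0+5$.

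First consider $N_{S_L,D,\tau\times L^r\times L[\sqrt{-1}]}$. Here $r\ge1$. Apply \eqref{eq:main} over $L$, with $\sigma=\tau\times L^r$, $a=H$ and $b=H-he_0$, where $0$ is one of the $r$ rational points. Then $a\cdot b=1$. Every other nonzero term has $\gamma\cdot H\ge1$, so all its classes have $H$-degree less than $h$. Their algebras are of the allowed kind. So the invariant is known by induction. Its rank is the rank of every invariant of class $D$.

Next consider the Witt class of $N_{S_L,D,\tau\times L^r}$. Here $r\ge2$. Apply \eqref{eq:point} to the class $D+H$, with $\sigma=\tau\times L^{r-1}$ and $b=H-(h+1)e_0$. The term of $P(\alpha)$ with $\gamma=H$ is exactly $N_{S_L,D,\tau\times L^r}$, because $b\cdot H=1$ and $N^\circ(H)=\qf1$.

The class $H$ is the only class of a rational curve with $|\gamma|=3$ and $\gamma\cdot H\le1$. So the other nonzero terms of $P(\alpha)$ have $2\le\gamma\cdot H\le h$ and $\beta\cdot H<h$. They are known by the previous paragraph and by induction. The nonzero terms of $Q(\alpha)$ have $\gamma\cdot H=\gamma'\cdot H\ge1$. Hence $\gamma\cdot H\le h$ and $\beta\cdot H<h$, and these terms are known as well.
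\end{proof}

\begin{thebibliography}{KLSW2}
\bibitem[AM]{AM} A. Asok and F. Morel, \emph{Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms}, Adv. Math. 227 (2011).
\bibitem[BRW]{BRW} E. Brugall\'e, J. Rau and K. Wickelgren, \emph{Welschinger--Witt invariants}, arXiv:2509.04172.
\bibitem[BW]{BW} E. Brugall\'e and K. Wickelgren, \emph{A quadratic Abramovich--Bertram formula}, arXiv:2506.17854.
\bibitem[Ch]{Chen} X. Chen, \emph{Steenrod pseudocycles, lifted cobordisms, and Solomon's relations for Welschinger's invariants}, arXiv:1809.08919.
\bibitem[CZ]{CZ} X. Chen and A. Zinger, \emph{WDVV-type relations for Welschinger's invariants: applications}, arXiv:1809.08938.
\bibitem[Ga]{Gat} A. Gathmann, \emph{Absolute and relative Gromov--Witten invariants of very ample hypersurfaces}, Duke Math. J. 115 (2002).
\bibitem[GHKS]{GHKS} W.-D. Geyer, G. Harder, M. Knebusch and W. Scharlau, \emph{Ein Residuensatz f\"ur symmetrische Bilinearformen}, Invent. Math. 11 (1970).
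\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[GMS]{GMS} S. Garibaldi, A. Merkurjev and J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, Amer. Math. Soc., 2003.
\bibitem[HS]{HS} A. Horev and J. P. Solomon, \emph{The open Gromov--Witten--Welschinger theory of blowups of the projective plane}, arXiv:1210.4034.
\bibitem[Is]{Isk} V. A. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).
\bibitem[JMPR]{JMPR} A. Jaramillo Puentes, H. Markwig, S. Pauli and F. R\"ohrle, \emph{Quadratically enriched plane curve counting via tropical geometry}, Oberwolfach Preprint 2025-03.
\bibitem[KLSW]{KLSW} J. L. Kass, M. Levine, J. P. Solomon and K. Wickelgren, \emph{A quadratically enriched count of rational curves}, arXiv:2307.01936, version of February 2026.
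\bibitem[KLSW2]{KLSW2} J. L. Kass, M. Levine, J. P. Solomon and K. Wickelgren, \emph{A relative orientation for the moduli space of stable maps to a del Pezzo surface}, preprint, 2023.
\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994).
\bibitem[Ko]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Le]{Lev} M. Levine, \emph{Toward an algebraic theory of Welschinger invariants}, arXiv:1808.02238.
\bibitem[LP]{LP} Y.-P. Lee and R. Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, arXiv:math/0104084.
\bibitem[RT]{RT} Y. Ruan and G. Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).
\bibitem[So]{Sol} J. P. Solomon, \emph{A differential equation for the open Gromov--Witten potential}, preprint, 2007.
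\bibitem[ST]{ST} J. P. Solomon and S. B. Tukachinsky, \emph{Relative quantum cohomology}, arXiv:1906.04795.
\bibitem[We]{Wel} J.-Y. Welschinger, \emph{Invariants of real symplectic $4$-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).
\end{thebibliography}

\end{document}
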